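# Illposedness of $C^1$ vortex patches: instantaneous loss of rectifiability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vortex patches keep $C^{1,\alpha}$ regularity for $0<\alpha<1$, while Kiselev and Luo showed that they can lose $C^2$ regularity instantly. We prove that the problem is illposed in $C^1$ as well, with a much more severe loss. For every $T>0$ we construct a $C^1$ patch, smooth except at one point, whose boundary has infinite length at every time $t\in(0,T]$. The main ingredient is a cascade of square waves that amplifies the compression of the boundary faster than it shrinks the compressed set.

## 1. Introduction

### 1.1. Vortex patches

Identifying the plane with $\mathbb C$, we write the 2D Euler equation as
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad \bar u(z,t)=\frac1{2\pi i}\int\frac{\omega(z',t)}{z-z'}\,dA(z').\tag{1.1}$$
A *domain* will mean the interior of a Jordan curve. By Yudovich's theorem [Yu], the datum $\mathbf 1_{\Omega_0}$ generates a unique global solution $\mathbf 1_{\Omega(t)}$, called a vortex patch. Here $\Omega(t)=\Phi_t(\Omega_0)$, and the flow maps $\Phi_t$ are homeomorphisms. Thus $\partial\Omega(t)$ is always a Jordan curve, and one asks how regular it is.

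### 1.2. Historical development

Chemin [Ch] and Bertozzi and Constantin [BC] proved that $C^{1,\alpha}$ regularity persists for all time. Kiselev and Luo [KL] constructed a $C^2$ patch whose curvature is instantly unbounded, although the boundary stays in $W^{2,p}$ for all $p<\infty$. They left the $C^1$ case open.

The closest result on that case is due to Lee [Le]. He proved that patches whose tangent has modulus of continuity $|\log r|^{-s}$, $s>3$, remain $C^1$ for a short time. For patches with corners, Elgindi and Jeong [EJ] showed that the corner structure is generally destroyed, and Elgindi and Jo [EJo] proved that acute corners form cusps instantly. The perimeter of a smooth patch can grow in time [CJ, DEJ], but it stays finite.

Besides the $C^1$ problem, Elgindi and Jeong raised the following question, and considered a positive answer unlikely [EJ, §1.5].

> *Can a patch with rectifiable boundary lose rectifiability instantaneously?*

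We show that it can, even if the initial boundary is $C^1$.

### 1.3. Main results

**Definition 1.1.** Let $\Omega_*$ be a smooth domain with flow $\Phi_t$, and let $\partial_s$ denote differentiation along $\partial\Omega_*$. A point $z_*\in\partial\Omega_*$ is *compressed on* $[0,T_*]$ if $\frac{d}{dt}|\partial_s\Phi_t(z_*)|<0$ on that interval.

**Theorem 1.2.** *Let $z_*\in\partial\Omega_*$ be compressed on $[0,T_*]$. There are $C^1$ domains $\Omega_0$, arbitrarily close to $\Omega_*$ in $C^1$, such that*
$$\operatorname{length}\partial\Omega(t)=\infty\qquad\text{for every }t\in(0,T_*].$$
*The curve $\partial\Omega_0$ is smooth except at $z_*$, and it agrees with $\partial\Omega_*$ outside any prescribed neighborhood of $z_*$.*

Compressed points are easy to find, which gives the following.

**Theorem 1.3.**

1. *For every $T>0$ there is a $C^1$ domain whose patch solution has a boundary of infinite length for all $t\in(0,T]$.*
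2. *The $C^1$ domains that have this property for some $T>0$ are dense among all $C^1$ domains.*

**Remark 1.4.**

1. The patch problem is therefore illposed in $C^1$ and in $C^{0,1}$, and also in the classes of chord-arc and of rectifiable curves.
2. The example of [KL] returns to $C^2$ at a discrete set of times. Here no time in $(0,T]$ is exceptional.
3. The datum depends on $T$. We obtain no explicit modulus of continuity for its tangent.

### 1.4. Outline of the proof

To each boundary particle $\xi$ we attach its *state*, the history $e(t)$ of its Lagrangian tangent vector. We perturb the initial boundary by successive waves of small slope, each much shorter than the last. In the short-wave limit, the new states are determined by the old ones through a periodic problem. A final wave of slope $\epsilon$ produces length of order at least $\epsilon\int|e(t)|^{-1}d\xi$. We make this integral large in two stages.

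First, we use weak waves to create very strong compression on some arc. We have no control on the size of this arc.

Second, we use that strong compression turns a suitable wave of tiny slope into a tall square wave. On its flat parts, the compression rate changes by an explicit amount with mean zero. We iterate, and keep the particles whose average increment is at least $\kappa$. Each step multiplies their measure by $e^{-O(\kappa^2)}$ and multiplies $|e|^{-1}$ by $e^{c\kappa}$. For small $\kappa$ the product diverges.

Several ideas are borrowed.

- The scheme of large deformation, oscillatory perturbation and gluing is due to Bourgain and Li [BL].
- Layers amplified by the strain of earlier layers appear in the work of Córdoba and Martínez-Zoroa [CM]. Our accounting of measure resembles that for staircase laminates [Fa].
- The constant frequency of weak waves is classical (see [BH]), and it is the mechanism of [KL].
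- We conjugate flows as in geometric control theory [Su], and construct the flat parts by the Lyapunov–Perron method.
- The logarithmic strain near a right angle goes back to Bahouri and Chemin [BaC].

### 1.5. Organization of the paper

Section 2 justifies the short-wave limit. Section 3 treats weak waves, and Section 4 constructs the square waves. Section 5 contains the iteration and the proofs of the theorems.

## 2. Short waves on a patch boundary

In this section we reduce the effect of a short wave to a periodic problem.

### 2.1. Preliminaries

We use the following facts from [BC], [Yu] and [MB, Ch. 8].

**(P1)** For $0<\alpha<1$, contour dynamics is a locally Lipschitz ODE on the open set of $C^{1,\alpha}$ embeddings. Its solutions are global and have Lipschitz velocity.

**(P2)** Let $\varphi$ be a transported $C^{1,\alpha}$ defining function of the patch. Put $W=\nabla^\perp\varphi$ and $\Gamma=2+\|W\|_{C^\alpha}+\sup_{\partial\Omega(t)}|W|^{-1}$. For a fixed radial mollifier $\varrho$ supported in the unit disk,
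$$\|W\cdot\nabla u\|_{C^\alpha}\le C\|\nabla u\|_\infty\Gamma,\qquad \Gamma(t)\le\Gamma(0)e^{C\int_0^t\|\nabla u\|_\infty},\qquad \|\nabla u-\varrho*\nabla u\|_\infty\le C\log\Gamma .$$
The constants do not depend on the size of the patch. The last bound is the near-field part of the logarithmic estimate of [BC]. Indeed, its kernel is supported in the unit disk and differs there from the singular kernel by a bounded function.

**(P3)** If initial patches in a fixed ball converge in $L^1$, their flows converge locally uniformly.

From now on $\alpha=1/10$. Choose coordinates in which $z_*=0$ and $\Omega_*$ is locally the region below a graph $h_*$, with $h_*(0)=h_*'(0)=0$. Our initial domains are obtained by replacing $h_*$ near $0$ with a nearby function $h$. For $h\in C^{1,\alpha}$, let $e^h(\xi)$ be the function
$$t\mapsto\partial_\xi\Phi_t(\xi+ih(\xi)).$$

A *state* is a function $e\in C^1([0,T];\mathbb C\setminus\{0\})$ with $\operatorname{Re}e(0)=1$. States carry the $C^1$ topology. We always write
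$$e'/e=-a+ib,\qquad w=|e|^2,$$
so that $a$ is the compression rate and $w'=-2aw$.

### 2.2. A weighted stability estimate

Put $\|v\|_{z_0}^2=\int|v|^2(1+|z-z_0|)^{-3/2}dA$. This weight is integrable along lines. It is also an $A_2$ weight, so Calderón–Zygmund operators are bounded in this norm [St, Ch. V].

**Lemma 2.1.** *Let $u$ and $u+v$ be continuous divergence-free fields on $\mathbb C\times[0,T]$. Assume that each transports its own vorticity, and that both vorticities take values in $[0,1]$. If $|\nabla u|\le\Lambda$ and $\sup_t\|v(t)\|_0<\infty$, then*
$$\|v(t)\|_{\Phi_t(z_0)}\le C(\Lambda,T)\|v(0)\|_{z_0},$$
*where $\Phi$ is the flow of $u$.*

*Proof.* Let $D=(\partial_t+u\cdot\nabla)v$. Since $v\cdot\nabla v=(\operatorname{curl}v)v^\perp+\frac12\nabla|v|^2$, we have
$$\operatorname{div}D=\operatorname{div}(v\cdot\nabla u),\qquad \operatorname{curl}D=-\operatorname{curl}\big(v\cdot\nabla u+(\operatorname{curl}v)v^\perp\big).$$
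So $D$ is a sum of Calderón–Zygmund operators applied to bounded multiples of $v$, plus a harmonic field.

Test this identity against a function of time multiplied by $R^{-2}\varrho((z-z_1)/R)$. By Cauchy–Schwarz and the linear growth of $u$, every term except the harmonic one is $O(R^{-1/4})$. By the mean value property, the harmonic field vanishes. Hence $\|D\|_{z_1}\le C(1+\Lambda)\|v\|_{z_1}$ for all $z_1$.

The maps $\Phi_t$ are bi-Lipschitz and preserve area. Gronwall's inequality for $\|v\circ\Phi_t\|_{z_0}$ finishes the proof. ∎

### 2.3. The periodic problem

Let $Z=X+iY\in\mathbb C/\mathbb Z$. For $0\le\omega\le1$, equal to $0$ for large $Y$ and to $1$ for large $-Y$, define $V=V_1+iV_2$ by
$$\bar V=G*\omega,\qquad G(Z)=\frac12+\frac1{2i}\cot\pi Z .$$
Let $\langle\cdot\rangle$ denote the mean in $X$. The kernel $G-\mathbf 1_{Y<0}$ has a simple pole, decays exponentially, and has zero horizontal means. Therefore, with absolute constants,
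$$\langle V\rangle=\int_Y^\infty\langle\omega\rangle,\qquad |V-\langle V\rangle|\le C_0,\qquad |V(Z)-V(Z')|\le C|Z-Z'|\Big(1+\log^+\frac1{|Z-Z'|}\Big).\tag{2.1}$$

The *periodic problem* for a state $e$ requires that $\omega$ be constant along the trajectories of
$$\dot Z=2(b+ia)Y+V.\tag{2.2}$$
In the variable $z=e(t)Z$, this is the vorticity equation for the divergence-free velocity $e'\bar Z+eV$. We denote by $u_e$ this velocity for the flat solution $\omega=\mathbf 1_{Y<0}$.

If $\omega$ is the indicator of the region below a periodic $C^{1,\alpha}$ curve $Z(\xi,t)$, then
$$\partial_tZ_\xi=2(b+ia)Y_\xi+\overline{SZ_\xi},\qquad S(\xi)=\int_0^1G\big(Z(\xi)-Z(\xi')\big)Y_\xi(\xi')\,d\xi'.\tag{2.3}$$
The integral is a boundary value from above. By the Plemelj–Privalov theorem,
$$\|S\|_{C^\alpha}\le C\|Y_\xi\|_{C^\alpha}\qquad\text{if }\|Z_\xi-1\|_{C^\alpha}\le\tfrac12.\tag{2.4}$$

Facts (P1) and (P2) hold for (2.2), with the same proofs. Near its pole, $G$ differs from the planar kernel by a smooth function. Its derivative decays exponentially, and the additional velocity is linear.

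Let $f=\omega-\mathbf 1_{Y<0}$ and $M_j=\int Y^jf\,dA$. Averaging the equation in $X$ gives
$$\partial_t\langle f\rangle+2aY\partial_Y\langle f\rangle+\partial_Y\langle fV_2\rangle=0.$$
Since $\operatorname{Im}G$ is odd, $\int fV_2=0$. Hence
$$M_0'=2aM_0,\qquad M_1'=4aM_1.\tag{2.5}$$
Two solutions with the same datum thus have the same $M_0$, so the difference of their velocities decays exponentially in $|Y|$. By Lemma 2.1, any solution with a $C^{1,\alpha}$ initial interface coincides with the regular one.

A *profile* is a real $1$-periodic function $\eta\in C^{1,\alpha}$ with mean zero. Solve (2.2) with $e(0)Z(\xi,0)=e(0)\xi+i\eta(\xi)$. The states
$$e_\eta(\xi)=e\,Z_\xi(\xi,\cdot)$$
are the *children* of $e$. They depend continuously on $(e,\eta,\xi)$. Adding a constant to $\eta$ only translates the solution, so it does not change the children.

**Lemma 2.2.** *For every $t$, we have $\int_0^1|e_\eta(\xi)(t)|\,d\xi\ge\|\eta\|_{L^2}/|e(t)|$.*

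*Proof.* Initially $Y=\eta/w(0)$ and $X=\xi+Y\operatorname{Im}e(0)$. Thus $M_0=0$ and $2M_1(0)=\|\eta\|_{L^2}^2/w(0)^2$. By (2.5), $2M_1(t)=\|\eta\|^2_{L^2}/w(t)^2$.

Since $M_0=0$, the interface meets $Y=0$, and so $2M_1\le(\operatorname{osc}Y)^2$. Therefore $\int_0^1|Z_\xi|\,d\xi\ge\|\eta\|_{L^2}/w(t)$. ∎

### 2.4. The short-wave limit

**Proposition 2.3.** *Let $h\in C^{1,\alpha}$. Take finitely many profiles $\eta_j$ and smooth cutoffs $\chi_j$ supported in the graph region. Put*
$$\eta^\xi=\sum_j\chi_j(\xi)\eta_j,\qquad h_\lambda(\xi)=h(\xi)+\lambda\eta^\xi(\xi/\lambda).$$
*Then, as $\lambda\to0$,*
$$e^{h_\lambda}(\xi)-\big(e^h(\xi)\big)_{\eta^\xi}(\xi/\lambda)\to0\quad\text{in }C^1[0,T],\text{ locally uniformly in }\xi.$$

*Proof.* Let $u$ and $u+v$ be the velocities for $h$ and $h_\lambda$.

**Step 1: the initial difference.** Let $\gamma_0(\xi)=\xi+ih(\xi)$. Let $d$ be the distance from $z$ to a compact arc of this graph containing the supports. The field $v(z,0)$ is generated by the signed layer between the two graphs.

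With a smooth cutoff, separate the part of the layer where $|\xi-\operatorname{Re}z|\le C\lambda$. This part contributes $O(\lambda^2/(\lambda+d))$. In the rest, replace the kernel by its value at $\gamma_0(\xi)$, and integrate by parts using periodic primitives of the $\eta_j$. The derivative of the cutoff gives another $O(\lambda^2/(\lambda+d))$. The other terms, including the Taylor remainder, are bounded by
$$C\lambda^2\int\big[(\lambda+|z-\gamma_0|)^{-1}+(\lambda+|z-\gamma_0|)^{-2}\big]d\xi .$$
Thus $|v(z,0)|\le C\lambda^2/(\lambda+d)$.

**Step 2: uniform bounds.** Rescale lengths and velocities by $\lambda^{-1}$. This preserves (1.1) and $\|\nabla u\|_\infty$. Now $|v(z,0)|\le C/(1+d)$, where $d$ is the distance to a uniformly Lipschitz graph. Hence $\sup_{z_0}\|v(0)\|_{z_0}\le C$.

By Lemma 2.1, this bound persists on $[0,T]$. In particular, $\varrho*\nabla(u+v)$ is bounded. The rescaled domains have defining functions with $\Gamma(0)\le C$ and with $W=1+ih_\lambda'$ on the graph. By (P2) and Gronwall's inequality, $\|\nabla(u+v)\|_\infty$ and $\Gamma$ are bounded independently of $\lambda$. Consequently, the states and their time derivatives are bounded in $C^\alpha$ as functions of the rescaled label.

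**Step 3: the limit.** Take $\lambda_n\to0$ and $\xi_n\in\lambda_n\mathbb Z$ with $\xi_n\to\xi_0$. Put $e=e^h(\xi_0)$. Use the rescaled frame that moves with the unperturbed particle $\xi_n$.

In this frame, $u\to u_e$ locally uniformly in space and time. Indeed, along times $t_n\to t$, any limit is divergence free and has the vorticity of $u_e(t)$. It also agrees with $u_e(t)$ on the line $e(t)\mathbb R$. The difference is antiholomorphic and vanishes on a line, so it is zero.

The fields $v$ are bounded and uniformly Lipschitz. By the proof of Lemma 2.1, $\partial_tv$ is bounded in $L^2_{\rm loc}$. So a subsequence converges locally uniformly, and the limit has bounded weighted norm.

The limit of $u+v$ solves the vorticity equation. Its initial vorticity is that of the periodic solution with profile $\eta^{\xi_0}$. The velocity of that solution also differs from $u_e$ by a field of bounded weighted norm, because $M_0=0$. By Liouville's theorem the two velocities agree initially, and by Lemma 2.1 they agree on $[0,T]$.

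Hence the boundary trajectories and their velocities converge locally uniformly to the periodic ones. The Hölder bounds of Step 2 give convergence of their derivatives in the label. Since the sequences were arbitrary, the proposition follows. ∎

## 3. Steering the state by weak waves

In this section we show that successive waves can prescribe the final part of a compressed state, up to an arbitrarily small error.

Fix $\epsilon\in(0,1)$, and let $\mathcal E$ be the open set of states with $|\operatorname{Im}e(0)|<\epsilon$. A profile is *admissible* for $e$ if $|\operatorname{Im}e(0)+\eta'|<\epsilon$ everywhere. A relatively closed set $\mathcal B\subset\mathcal E$ is *hereditary* if it contains all children of its elements under admissible profiles.

Let $T_0\in(0,1)$ be the absolute constant of Proposition 4.1 below. Given $\sigma>0$, choose $\delta_0=\delta_0(\sigma)>0$ and $\delta$ so that
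$$5\delta_0<T_0,\qquad e^{-2\sigma(\pi-5\delta_0)}<\cos(5\delta_0/2),\qquad \delta=\min(\delta_0,T/6).\tag{3.1}$$

**Proposition 3.1.** *Suppose $e_0,e_1\in\mathcal E$ agree on $[0,T-4\delta]$, and both satisfy $a>\sigma$ on $[0,T]$. Then every hereditary set $\mathcal B$ containing $e_0$ contains $e_1$.*

Call $f$ *tangent* to $\mathcal B$ at $e$ if $\operatorname{dist}(e+rf,\mathcal B)=o(r)$ as $r\downarrow0$. The tangent vectors at $e$ form a closed cone. We use the invariance theorem in Banach spaces [Ma]: if a locally Lipschitz vector field is tangent to a relatively closed set at each of its points, then its forward flow preserves that set.

### 3.1. The linearized problem

For $\psi$ in the real span of $\cos(t/2)$ and $\sin(t/2)$, define a smooth vector field on states by $\mathcal F_\psi(e)=e\zeta$, where
$$\zeta(0)=\frac{i\psi(0)}{e(0)},\qquad \operatorname{Im}\zeta=\frac\psi w,\qquad \operatorname{Re}\zeta'=\Big(2b-\frac12\Big)\frac{\psi}{w}.\tag{3.2}$$

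**Lemma 3.2.** *The local flow of $\mathcal F_\psi$ is $e\mapsto e+s\mathcal F_\psi(e)$. It preserves hereditary sets for both signs of $s$. Moreover,*
$$D\mathcal F_\psi\,\mathcal F_{\tilde\psi}+D\mathcal F_{\tilde\psi}\,\mathcal F_\psi=0.\tag{3.3}$$

*Proof.* Take $\eta'=r\cos2\pi\xi$ with $r$ small. By (2.3) and (2.4), $Z_\xi-1$ and its time derivative are $O(r)$ in $C^\alpha$. Hence $S=-\Pi Y_\xi+o(r)$ uniformly, where $\Pi$ is the projection onto positive frequencies. By compactness, $(Z_\xi-1)/r$ converges in $C^1_t$ to the unique solution $p+iq$ of
$$\partial_t(p+iq)=2(b+ia)q-\overline{\Pi q}$$
with the corresponding datum. This solution has $q=\cos(2\pi\xi-t/2)/w$ and $\partial_tp=(2b-\frac12)q$. Therefore
$$e_\eta(\xi)=e+r\mathcal F_\psi(e)+o(r),\qquad \psi=\cos(2\pi\xi-t/2).$$
Varying $\xi$, we see that every $\mathcal F_\psi$ is tangent to every hereditary set. The invariance theorem then applies to $\pm\mathcal F_\psi$.

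In terms of $f=e\zeta$, the conditions (3.2) read
$$f(0)=i\psi(0),\qquad \operatorname{Im}(\bar ef)=\psi,\qquad \operatorname{Re}(\bar ef'-\bar e'f)=-\psi/2 .$$
These are unchanged when $e$ is replaced by $e+sf$ with $s$ real. So the orbits are straight lines, and $D\mathcal F_\psi\,\mathcal F_\psi=0$. Polarizing in $\psi$ gives (3.3). ∎

### 3.2. Proof of Proposition 3.1

We claim that if $e\in\mathcal B$ has $a>\sigma$, and $g\in C^1([0,T];\mathbb C)$ vanishes on $[0,T-4\delta]$, then $eg$ is tangent to $\mathcal B$ at $e$. This suffices. With $g=\log(e_1/e_0)$, the orbit $e_0\exp(rg)$, $0\le r\le1$, stays in the open set $\{a>\sigma\}$, and hence in $\mathcal B$.

**Step 1: conjugated flows.** Take $\psi=\cos\frac{t-T}2$ and $\tilde\psi=\sin\frac{t-T}2$, with flows $\Theta$ and $\tilde\Theta$. Let $\zeta$ be as in (3.2), and put $f_s=\mathcal F_{\tilde\psi}(\Theta_se)$. By (3.3),
$$\partial_r\big|_{r=0}\Theta_{-s}\tilde\Theta_r\Theta_se=f_s+s\,\partial_sf_s .$$
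Composing such maps shows that all real linear combinations of these vectors, for small $s$, are tangent to $\mathcal B$. So the closed real span of the Taylor coefficients of $f_s$ at $s=0$ consists of tangent vectors. For a real polynomial $Q$, this span contains
$$\Lambda_Q[f]=\frac1{2\pi i}\oint f_{-1/z}\,Q(z)\frac{dz}z,$$
where the integral is over a large circle. Note that $\Lambda_Q[(1+s\zeta)^{-1}]=Q(\zeta)$.

**Step 2: an explicit formula.** Let $t_1=T-5\delta$ and $t_2=T-4\delta$. On $[t_1,T]$ put $m=\tilde\psi/\psi$, so that $m'>0$.

At the state $\Theta_se=e(1+s\zeta)$, the solution of (3.2) for $\psi$ is $\zeta_s=\zeta/(1+s\zeta)$. The solution $\tilde\zeta_s$ for $\tilde\psi$ satisfies $\operatorname{Im}\tilde\zeta_s=m\operatorname{Im}\zeta_s$ and $\operatorname{Re}\tilde\zeta_s'=m\operatorname{Re}\zeta_s'$. Integrating by parts gives
$$\frac{f_s}e=m\zeta+(1+s\zeta)\Big(c_s-\int_{t_1}^tm'\operatorname{Re}\zeta_s\Big),\qquad c_s=(\tilde\zeta_s-m\zeta_s)(t_1).$$
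If $Q(0)=0$, it follows that on $[t_1,T]$
$$\frac{\Lambda_Q[f]}e=\Lambda_Q[(1+s\zeta)c_s]+\zeta\int_{t_1}^tm'\operatorname{Re}Q(\zeta)-\int_{t_1}^tm'\operatorname{Re}\big(\zeta Q(\zeta)\big).\tag{3.4}$$

**Step 3: polynomial approximation.** The function $\operatorname{Im}\zeta=\psi/w$ is nonnegative and strictly increasing for $t\ge T-\pi$. By (3.1) and $a>\sigma$, we also have $|\operatorname{Im}\zeta|\le\operatorname{Im}\zeta(t_1)$ on $[0,t_1]$. Let
$$\mathcal R=\{|\operatorname{Re}z|\le1+\|\zeta\|_\infty,\ |\operatorname{Im}z|\le\operatorname{Im}\zeta(t_2)\},\qquad \mathcal C=\mathcal R\cup\zeta([t_2,T])\cup\bar\zeta([t_2,T]).$$
The set $\mathcal C$ is a rectangle with two disjoint simple arcs attached at their endpoints. Its complement is therefore connected.

Write $g=\zeta g_1-g_2$ with real $g_1,g_2\in C^1$ vanishing on $[0,t_2]$. Define a continuous function $q$ on $\mathcal C$ by setting $q=0$ on $\mathcal R$, $q(\bar z)=\overline{q(z)}$, and
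$$m'\operatorname{Re}q(\zeta)=g_1',\qquad m'\operatorname{Re}(\zeta q(\zeta))=g_2'\qquad\text{on }[t_2,T].$$
By Mergelyan's theorem, there are polynomials $Q_n\to q$ uniformly on $\mathcal C$. After symmetrizing and subtracting $Q_n(0)$, we may assume that they are real and vanish at $0$.

By (3.2), both $f_s|_{[0,t_1]}$ and $c_s$ extend holomorphically to those $s$ for which $1+s\zeta$ and $1+s\bar\zeta$ have no zero on $[0,t_1]$. For these terms we can move the contour to $\partial\mathcal R$, where $Q_n\to0$. So $\Lambda_{Q_n}[f]\to0$ in $C^1[0,t_1]$, and the first term of (3.4) tends to $0$ in $C^1[t_1,T]$. The other two terms tend to $g$. Hence $\Lambda_{Q_n}[f]\to eg$ in $C^1[0,T]$, which proves the claim. ∎

## 4. Square waves under strong compression

In this section we construct one step of the cascade. For a state $e$, put
$$\theta(t)=-\int_t^Tb,\qquad \Sigma=(a+ib)e^{-2i\theta}=-\frac{\bar e'}{e}\cdot\frac{e(T)}{\bar e(T)}.$$
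Given $\tau<T$, define on $[\tau,T]$
$$\varsigma'=2b-2a\varsigma,\qquad \varsigma(\tau)=0,\qquad P=\frac{e^{-2i\theta}}{1-i\varsigma}.$$
Finally, let $E=(0,\frac12)$ and $k(x)=\frac1{2\pi}\log|\cot\pi x|$.

**Proposition 4.1.** *There is an absolute constant $T_0\in(0,1)$ with the following property. Fix $T,B>0$ and $x_0\in(0,\frac14)$, and let $N$ be large depending on them. Let $N^{-3/4}\le T-\tau\le\min(T_0,T)$, and let $e$ be a state with*
$$|e(0)|\le2,\qquad |b|\le Ba\ \text{ on }[0,T],\qquad a\ge N\text{ and }|b|\le a\ \text{ on }[\tau,T].$$
*Then there are a profile $\eta$ with $\|\eta'\|_\infty\le Cw(\tau)$, and a circle diffeomorphism $\xi(x)$ with derivative $1+O(N^{-1/5})$, such that the following holds.*

*For $x\in[x_0,\frac12-x_0]$, the children $\tilde e=e_\eta(\xi(x))$ (upper sign) and $\tilde e=e_\eta(\xi(x+\frac12))$ (lower sign) satisfy:*

1. *On $[0,\tau]$, $\ |\tilde\theta-\theta|+|\tilde\Sigma-\Sigma|\le CN^{-1/5}w(\tau)/w(t)$.*
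2. *On $[\tau,T]$, $\ |\tilde\theta-\theta|\le CN^{-1/5}$ and $|\tilde\Sigma-\Sigma|\le C$.*
3. *On $[\tau+N^{-3/4},T]$, $\ \tilde\Sigma-\Sigma=(\tilde k\pm\frac i4)P+O(N^{-1/5})$, where $k(x)\le\tilde k(t)\le C$.*

*All constants depend only on $T,B,x_0$.*

We first construct the solution on $[\tau,T]$, and then continue it backward. On $[\tau,T]$ we have $|\varsigma|\le1$. In the coordinate $x=X-\varsigma Y$, equation (2.2) becomes
$$\dot x=U:=\operatorname{Re}\big((1-i\varsigma)\bar V\big),\qquad \dot Y=2aY+V_2.\tag{4.1}$$

### 4.1. The ideal square wave

Write $Z=x+(\varsigma+i)y$. For a function $\phi$ on $E$, the crests and troughs of a tall square wave are modeled by
$$\omega_+^\phi=\mathbf 1_{\{x\in E,\ y<\phi(x)\}},\qquad \omega^\phi_-=1-\mathbf 1_{\{x\in E,\ y>\phi(x)\}}.$$
In both cases $V-\langle V\rangle$ is defined by the kernel $G-\mathbf 1_{Y<0}$.

**Lemma 4.2.** *For the vorticity $\omega^0_\pm$, on the line $y=0$,*
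$$\partial_x\bar V=-\frac{k(x)\pm i/4}{1-i\varsigma}\quad(x\in E),\qquad U-\langle U\rangle=U_0(x):=-\int_0^xk\quad(x\in\mathbb R).$$

*Proof.* We have $\omega_\pm^0-\mathbf 1_{y<0}=\mp\mathbf 1_{\{x\notin E,\ \pm y<0\}}$. Convolve with $G'$ and integrate first in $y$, using $G(i\infty)=0$ and $G(-i\infty)=1$. For $x\in E$ this gives
$$\partial_x\bar V=\frac1{\varsigma+i}\int_{1/2}^1\Big(\pm\frac12+\frac1{2i}\cot\pi(x-x')\Big)dx'=\frac{\pm\frac14-ik(x)}{\varsigma+i}.$$
Both $\partial_x\omega_\pm^0$ and $k$ change sign under $x\mapsto x+\frac12$, so $U_x=-k$ on the whole line. Since $\int_Ek=0$, the function $U_0$ also changes sign under this shift. It therefore has mean zero. ∎

Note that $U_0<0$ on $E$. Also $|U_0|\le Cd\log(1/d)$, where $d(x)=\operatorname{dist}(x,\frac12\mathbb Z)$.

### 4.2. Functional setup

Let $L=\log N$ and $H(t)=w(\tau)/(Nw(t))$, so that $H'=2aH$. Define $\tau^+$ by $H(\tau^+)=2L$. Then $\tau^+-\tau\le L/N$.

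The flat parts of the wave will lie near $Y=\pm H$. We use the two charts
$$x_\pm=x-c_\pm(t),\qquad y_\pm=Y\mp H(t),$$
and drop the subscripts when working in one of them.

We do not resolve the corners. They will be confined to strips of half-width $\rho(t)$, where
$$\rho(\tau)=N^{-1/2},\qquad \rho'=L^2\ \text{ for }t<\tau^+,\qquad \rho'=8C_1L\rho\ \text{ for }t>\tau^+.$$
Here $C_1\ge1$ is the absolute constant in (4.2) below. If $T_0$ is small, then $\rho\le N^{-1/4}$.

Put $E_t=(\rho,\frac12-\rho)$ and $\ell(y)=N^{-1/2}(|y|-N^{-1/2})_+$. Define two disjoint regions by
$$D_t^\pm=\begin{cases}\{x_\pm\in E_t,\ |Y|<4L\},&t<\tau^+,\\[2pt] \{d(x_\pm)>\rho+\ell(y_\pm),\ |y_\pm|<L\},&t\ge\tau^+.\end{cases}$$

Let $A=2+2C_0$. Let $\mathcal K$ be the closed convex set of tuples $(\omega,\phi_\pm,c_\pm)$ satisfying the following conditions.

- $\omega\in C([\tau,T];L^1_{\rm loc})$ takes values in $[0,1]$ and equals $\mathbf 1_{Y<0}$ for $|Y|>AH(t)$.
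- $\phi_\pm\in C(\bar E\times[\tau,T])$, with $|\phi_\pm|\le C_0/N$ and $\|\phi_\pm(t)\|_{C^{1,\alpha}}\le N^{-1/2}$.
- $c_\pm\in C[\tau,T]$, with $c_+=0$ and $c_-=\frac12$ on $[\tau,\tau^+]$.

We use the $C_tL^1$ distance for $\omega$, and uniform distances for the other components.

Given a tuple, let $\hat\omega$ equal $\omega_\pm^{\phi_\pm}$ on $D_t^\pm$, in the respective chart, and equal $\omega$ elsewhere. Let $V$ and $U$ be generated by $\hat\omega$. Put
$$U_\pm=U\ \text{ for }t<\tau^+,\qquad U_\pm=U-\langle U\rangle|_{y_\pm=0}\ \text{ for }t\ge\tau^+.$$
In either chart, let $\mathsf u(x,t)$ and $\mathsf v(x,t)$ be the values of $U_\pm$ and $V_2$ at $(x,\phi_\pm(x,t))$, for $x\in\bar E_t$. Extend them to $\mathbb R$ by their endpoint values. Finally, let $r(x,t)=\min(\frac14,\operatorname{dist}(x,\partial E_t))$.

### 4.3. Estimates of the velocity

**Lemma 4.3.** *For $t<\tau^+$ and $|Y|\le4L$, we have $|U_\pm|\le CL$. For $t\ge\tau^+$,*
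$$|U_\pm(x,0)-U_0(x)|\le CL\rho,\qquad |U_\pm(x,y)|\le C_1L\big(\rho+d(x)+|y|\big).\tag{4.2}$$
*For all $t$, and for $f=\mathsf u_x$ or $f=\mathsf v_x$,*
$$|f(x)|\le C\log\frac1{r(x)},\qquad |f(x)-f(x')|\le C|x-x'|^\alpha\big(r(x)^{-2\alpha}+r(x')^{-2\alpha}\big).\tag{4.3}$$
*These constants are absolute.*

*Finally, let $S$ be the value of $\partial_Z\bar V$ on the graph, taken from above. For $t\ge\tau^+$ and $x$ in a fixed compact subset of $E$,*
$$S=-\frac{k(x)\pm i/4}{1-i\varsigma}+O(\rho).\tag{4.4}$$

*Proof.* The first bound follows from (2.1), since $\hat\omega=0$ for $Y>2AL$.

For $t\ge\tau^+$, the difference $\hat\omega-\omega_\pm^0$ is supported in
$$\{d(x)\le\rho(1+|y|)\}\cup\{|y|\le C_0/N\}\cup\{|y|\ge L\}.\tag{4.5}$$
Centered at any point of $y=0$, the kernel $|G-\mathbf 1_{Y<0}|$ has integral $O(L\rho)$ over this set. With Lemma 4.2, this gives the first part of (4.2). The second part follows from the bound on $U_0$ and from (2.1).

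Extend $\phi=\phi_\pm$ periodically, increasing its $L^\infty$ and $C^{1,\alpha}$ norms by at most a constant factor. Split
$$\hat\omega=\mathbf 1_{y<\phi}+(\hat\omega-\mathbf 1_{y<\phi}),\qquad\text{and accordingly}\qquad S=S_1+S_2.$$
By (2.4), $\|S_1\|_{C^\alpha}\le CN^{-1/2}$. The second vorticity vanishes in a disk of radius $cr(x)$ around the point of the graph above $x\in E_t$. Hence $|S_2|\le C\log(1/r)$ and $|\partial_xS_2|\le C/r$.

The derivative of $\bar V$ along the graph is $S\,(1+(\varsigma+i)\phi_x)$. This gives the first part of (4.3). It also gives the second part when $|x-x'|\le\frac14\max(r(x),r(x'))$. For the remaining pairs, use the first part and $\log(1/r)\le Cr^{-\alpha}$.

To get (4.4), compare $\hat\omega-\mathbf 1_{y<\phi}$ with $\omega_\pm^0-\mathbf 1_{y<0}$. Both vanish in a fixed disk around the point in question. By (4.5), their difference has norm $O(\rho)$ in $L^1(e^{-|y|}dA)$. Lemma 4.2 now applies. ∎

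### 4.4. The fixed-point argument

We define a map on $\mathcal K$, marking its values with a star.

Take $\chi\in C_c^\infty(E;[0,1])$ equal to $1$ on $E_\tau$, with $|\chi^{(j)}|\le C_jN^{j/2}$. Let $\omega^*$ be the indicator of the region below the graph
$$Y=\chi(x_+)\big(N^{-1}+\phi_+(x_+,\tau)\big)+\chi(x_-)\big(-N^{-1}+\phi_-(x_-,\tau)\big),\tag{4.6}$$
transported from time $\tau$ by (4.1) with the velocity of $\hat\omega$.

For $t\ge\tau^+$, let $(c_\pm^*)'=\langle U\rangle|_{y_\pm=0}$. In each chart, let
$$\phi^*(x,t)=-\int_t^T\frac{w(s)}{w(t)}\,\mathsf v(x_s,s)\,ds,\qquad\text{where }\ \frac{dx_s}{ds}=\mathsf u(x_s,s),\quad x_t=x.\tag{4.7}$$

**Lemma 4.4.** *If $T_0$ is small, this map has a fixed point in $\mathcal K$.*

*Proof.* Along trajectories, $|(Y/H)'|\le C_0/H$, and $\int_\tau^TH^{-1}\le\frac12$. So $\omega^*$ satisfies its constraint. Also $|\phi^*|\le C_0/N$, because $w(s)/w(t)\le e^{-2N(s-t)}$.

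It remains to estimate $\phi_x^*$. If $x\notin E_t$ or $r\le N^{-1/2}$, Lemma 4.3 gives $|\mathsf u|\le\rho'/2$. Moreover $\rho'/2\ge N^{-1/2}$. So characteristics can only leave $E_t$, and they do so transversally. Along each of them,
$$r(x_s,s)\ge N^{-1/2}|s-s_*|\qquad\text{for some }s_*\in[\tau,T].$$
Since $2\alpha=1/5$, it follows that
$$\int_t^T\log\frac1r\,ds\le T_0L+C,\qquad \int_t^Tr^{-2\alpha}ds\le CN^{1/10},\qquad \int_t^T\frac{w(s)}{w(t)}r^{-2\alpha}ds\le CN^{-7/10}.$$

By (4.3), all difference quotients of $\mathsf u$ and $\mathsf v$ based at $x$ are $O(\log(1/r(x)))$. So dominated convergence allows us to differentiate in $x$, and
$$\partial_xx_s=\exp\int_t^s\mathsf u_x\le N^{1/100}$$
if $T_0$ is small. The second part of (4.3) then gives $[\partial_xx_s]_{C^\alpha}\le CN^{2/100+1/10}$. Differentiating (4.7), we obtain
$$\|\phi^*_x\|_{C^\alpha}\le CN^{-7/10+2/100+1/10}=o(N^{-1/2}).$$
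Thus $\mathcal K$ is mapped into itself.

The functions $\phi^*_\pm$ and $c_\pm^*$ are equi-Lipschitz. The flows of (4.1) and their inverses are equicontinuous on bounded sets and have Jacobians independent of the tuple. The graphs (4.6) form a precompact family. So the image of the map is precompact.

If a sequence of tuples converges, the velocities converge locally uniformly at each time, with a common log-Lipschitz bound. Their flows and characteristics then converge, so the map is continuous. Schauder's theorem gives a fixed point. ∎

**Lemma 4.5.** *At a fixed point, $\hat\omega=\omega$.*

*Proof.* In either chart, trajectories satisfy $\dot x=U_\pm$ and $\dot y=2ay+V_2$. By (4.7), the graph of $\phi_\pm$ over $E_t$ consists of trajectories. By uniqueness, no other trajectory crosses it.

For $t<\tau^+$, no trajectory enters $D_t^\pm$. Indeed, the lateral sides move inward at speed $L^2>|U_\pm|$, and $|Y|$ increases at $|Y|=4L$. The identity $\hat\omega=\omega$ holds at time $\tau$ by (4.6). It therefore holds for all $t<\tau^+$.

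At time $\tau^+$, the new regions lie in the union of the limits of the old ones. The prescribed patterns agree there, because $H(\tau^+)=2L$.

For $t>\tau^+$, the quantity $|y|$ increases whenever $|y|\ge N^{-1/2}$. In particular, nothing enters through $|y|=L$. Moreover, $\ell(y)$ is nondecreasing along trajectories, and $\frac d{dt}\ell(y)\ge N^{1/2}|y|$ when $|y|>N^{-1/2}$. On the sides $d=\rho+\ell$, estimate (4.2) gives
$$|U_\pm|\le2C_1L(\rho+|y|)\le\tfrac12\rho'+\tfrac d{dt}\ell(y).$$
So nothing enters there either. Each point of $D_t^\pm$ thus comes from the same component of $D^\pm_{\tau^+}$, and from the same side of the graph. This proves the lemma. ∎

### 4.5. Proof of Proposition 4.1

By Lemma 4.5 and uniqueness, $\omega$ is the regular solution of the periodic problem on $[\tau,T]$ with datum (4.6). Label its interface by the value of $x$ at time $\tau$.

**Step 1: backward continuation.** The bounds on $\chi$ and $\phi_\pm$ give $\|Z_x(\tau)-1\|_{C^\alpha}\le N^{-2/5}$. Solve (2.3) backward from $\tau$. As long as (2.4) applies, Gronwall's inequality gives
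$$\|Y_x(t)\|_{C^\alpha}\le CN^{-2/5}\frac{w(\tau)}{w(t)},\qquad \|X_x(t)-1\|_{C^\alpha}\le CN^{-2/5}\int_t^\tau(1+|b|)\frac{w(\tau)}{w(s)}ds\le CN^{-2/5}.\tag{4.8}$$
The last inequality uses $|b|\le Ba$ and $(1/w)'=2a/w$. For large $N$, these bounds therefore hold on all of $[0,\tau]$.

Write $e(0)Z(x,0)=e(0)\xi+i\eta(\xi)$. Thus $\xi=\operatorname{Re}(e(0)Z(x,0))$ and $\eta=w(0)Y(x,0)$. Subtract the mean of $\eta$. The stated bounds on $\eta'$ and $\xi(x)$ follow from (4.8).

**Step 2: the children.** Follow a particle that starts at $x\in[x_0,\frac12-x_0]$ in either chart. Before time $\tau^+$, it moves horizontally by $O(L^2/N)$. Afterward, by (4.2) and (2.1),
$$\dot x=U_0(x)+O(N^{-1/5}).$$
Since $-Cd\log(1/d)\le U_0<0$ on $E$, the particle stays in a fixed compact subset of $E$, and $x(t)\le x+O(N^{-1/5})$. As $k$ is decreasing on $E$, we get $k(x(t))\ge k(x)-O(N^{-1/5})$.

Because $\phi_\pm(\cdot,T)=0$, the ratio $\tilde e(T)/e(T)$ is positive. So (2.3) gives
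$$\tilde\theta=\theta+\arg Z_x,\qquad \tilde\Sigma=\Sigma-e^{-2i\theta}S.$$
Now (1) follows from (4.8) and (2.4). Assertion (2) follows from $|\partial_x\phi_\pm|\le N^{-1/2}$ and (4.3). Assertion (3) follows from (4.4). ∎

## 5. Illposedness of $C^1$ patches

In this section we iterate the square waves, transfer the result to actual patches, and glue the resulting perturbations.

### 5.1. Reformulation in terms of states

Fix $T,\sigma,\epsilon$, and let $\delta$ be given by (3.1). For a lower semicontinuous function $F:\mathcal E\to[0,\infty]$, put
$$RF(e)=\sup_{\eta\text{ admissible}}\int_0^1F(e_\eta(\xi))\,d\xi .$$
Then $RF\ge F$, and $RF$ is lower semicontinuous by Fatou's lemma.

**Lemma 5.1.** *Let $I$ be an open interval with $0\notin\bar I$. Suppose $h\in C^{1,\alpha}$, $|h'|<\epsilon$ on $I$, and $\int_IRF(e^h)\,d\xi>M$. Then there is $\tilde h\in C^{1,\alpha}$, with $\tilde h-h$ compactly supported in $I$, such that*
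$$|\tilde h'|<\epsilon\ \text{ on }I,\qquad \int_IF(e^{\tilde h})\,d\xi>M.$$
*Moreover, $e^{\tilde h}(0)$ can be taken arbitrarily close to $e^h(0)$ in $C^1[0,T_*]$.*

*Proof.* Choose a compact subinterval of $I$, and on it a continuous function $g<RF(e^h)$ with $\int g>M$. At each point, some admissible profile makes the average of $F$ over the children exceed $g$. By lower semicontinuity, the same profile works nearby. So there are finitely many disjoint closed intervals $I_j\subset I$, and profiles $\eta_j$ admissible on them, with
$$\sum_j\int_{I_j}\int_0^1F\big((e^h(\xi))_{\eta_j}(\xi')\big)\,d\xi'\,d\xi>M.$$

Take cutoffs $0\le\chi_j\le1$ with disjoint supports, equal to $1$ on $I_j$ and supported where $\eta_j$ is admissible. Apply Proposition 2.3. Since $\xi/\lambda$ equidistributes modulo $1$ and $F$ is lower semicontinuous, $\tilde h=h_\lambda$ works for small $\lambda$. ∎

We will use the functions
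$$F_0(e)=\mathbf 1_{\{|\operatorname{Im}e(0)|<\epsilon/2\}}\min_{T-\delta\le t\le T}\frac1{|e(t)|},\qquad F_\infty=\sup_nR^nF_0 .$$
By monotone convergence, $RF_\infty=F_\infty$.

### 5.2. A cone estimate

**Lemma 5.2.** *Suppose $|\arg\Sigma|\le\beta\le\frac1{10}$ on $[t_0,T]$, and let $\tau\ge t_0$. Then $|\arg(a+ib)|\le2\beta$ on $[t_0,T]$. On $[\tau,T]$ we have $|\arg P|\le\beta$ and $|P|\ge\frac9{10}$.*

*Proof.* With $\vartheta=\theta-\arctan\varsigma$, direct computation gives
$$\theta'=\operatorname{Im}(\Sigma e^{2i\theta}),\qquad \vartheta'=-\operatorname{Im}(\Sigma e^{2i\vartheta}),\qquad P=\cos(\theta-\vartheta)\,e^{-i(\theta+\vartheta)}.$$
The interval $[-\beta/2,\beta/2]$ is backward invariant for the first equation and forward invariant for the second. Since $\theta(T)=0$ and $\vartheta(\tau)=\theta(\tau)$, both angles stay in this interval. ∎

### 5.3. The cascade

**Proposition 5.3.** *Let $e_*$ be a state with $e_*(0)=1$ and $a_*>\sigma$. Then $F_\infty=\infty$ in a neighborhood of $e_*$.*

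*Proof.* **Step 1: choice of constants.** Let $x_1,\dots,x_m$ be independent and uniform in $E$, each with an independent fair sign. Call the outcome *successful* if
$$x_i\in[x_0,\tfrac12-x_0]\text{ for all }i,\qquad \text{the signs sum to }0,\qquad \sum_ik(x_i)\ge K:=\kappa m .$$

The variable $k(x_1)$ has mean zero, positive variance, and finite exponential moments near $0$. By Cramér's theorem [DZ, §2.2], the last condition has probability $e^{-m(\mathcal I(\kappa)+o(1))}$, where $\mathcal I(\kappa)=O(\kappa^2)$. For even $m$, the sign condition has probability of order $m^{-1/2}$.

Choose $\kappa>0$ with $\mathcal I(\kappa)<\kappa\delta/4$, then $m$ large and even, and then $x_0$ small. The probability $p_0$ of success then satisfies
$$p_0e^{K\delta/4}>2.\tag{5.1}$$
Put $B_*=1+\|b_*\|_\infty/\sigma$ and $J=[T-3\delta,T]$. Let $n_0$ be a large integer. All constants below are independent of $n_0$.

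**Step 2: reduction to strong compression.** Let $\mathcal U$ be the open set of states with
$$|\operatorname{Im}e(0)|<\epsilon/4,\qquad a>\sigma\text{ and }|b|<B_*a\ \text{ on }[0,T],\qquad |\Sigma-Kn_0|<1\ \text{ on }J.$$
It contains a state that agrees with $e_*$ on $[0,T-4\delta]$. To obtain one, take $a+ib=(1-\chi)(a_*+ib_*)+\chi Kn_0$, where $\chi$ rises from $0$ to $1$ on $[T-4\delta,T-3\delta]$.

Let $\mathcal G$ be the interior of $\{F_\infty=\infty\}$. Suppose an admissible child of $e$ lies in $\mathcal G$. Then every state near $e$ has children in $\mathcal G$ for an open set of labels, so $e\in\mathcal G$. Thus $\mathcal E\setminus\mathcal G$ is hereditary. By Proposition 3.1, it suffices to show that $F_\infty=\infty$ on $\mathcal U$.

**Step 3: the inductive bounds.** Define
$$\tau_j=T-2\delta-j^{-1/2},\qquad \beta_j=\tfrac1{10}\big(1-(j+1)^{-1/10}\big),\qquad \mu_n(t)=\min\big(\{n\}\cup\{j\ge n_0:\tau_j>t\}\big).$$
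Start from $e_{n_0}\in\mathcal U$. To pass from $e_j$ to $e_{j+1}$, apply Proposition 4.1 $m$ times in succession, with $\tau=\tau_j$, $N=Kj/5$ and $B=3B_*$. Select the children according to a successful outcome.

We claim that all these profiles are admissible, and that every resulting $e_n$ satisfies
$$|\operatorname{Im}e_n(0)|<\epsilon/2,\qquad a_n\ge\sigma/2,\qquad |b_n|\le2B_*a_n\qquad\text{on }[0,T],\tag{5.2}$$
$$|\arg\Sigma_n|\le\beta_n,\qquad a_n\ge K\mu_n/4\qquad\text{on }J.\tag{5.3}$$
These bounds hold for $n=n_0$. Assume them for $n_0\le j<n$. Since $\tau_{i+1}-\tau_i\approx i^{-3/2}$, (5.3) gives
$$\int_{\tau_i}^{\tau_j}a_j\ge c(\sqrt j-\sqrt i)\quad(n_0\le i\le j),\qquad \int_{T-3\delta}^{\tau_j}a_j\ge c\sqrt j .\tag{5.4}$$

By Lemma 5.2, $e_j$ satisfies the hypotheses of Proposition 4.1 with room to spare. Each application changes $a+ib=\Sigma e^{2i\theta}$ by $O(N^{-1/5}a)$. By the equation for $\varsigma$, it changes $\varsigma$ and $P$ by $O(N^{-1/5})$. So the hypotheses persist through all $m$ applications, and $a\ge a_j/2$ throughout.

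In particular, these profiles have slopes $O(e^{-c\sqrt j})$. The sum of the slopes over $j\ge n_0$ is small. This proves admissibility and the first part of (5.2).

Let $\Delta_j=\Sigma_{j+1}-\Sigma_j$. In a successful outcome, the terms $\pm i/4$ cancel. Proposition 4.1 and Lemma 5.2 therefore give $|\Delta_j|\le C$ everywhere, and
$$|\Delta_j|+|\theta_{j+1}-\theta_j|\le Ce^{-\int_t^{\tau_j}a_j}\qquad(t\le\tau_j),\tag{5.5}$$
$$\Delta_j=K_j(t)+O(j^{-1/5}),\qquad |K_j|\ge\tfrac9{10}K,\qquad |\arg K_j|\le\beta_j\qquad(t\ge\tau_j+Cj^{-3/4}).\tag{5.6}$$

**Step 4: closing the induction.** Fix $t\in J$, and let $\mu=\mu_n(t)$.

For $j<\mu$ we have $t\ge\tau_{\mu-1}$, so (5.6) applies to all but $O(\mu^{3/4})$ of the indices $n_0\le j<\mu$. Set $K_j=K$ for the exceptional indices, and also for $0\le j<n_0$. By (5.4) and (5.5), the indices $j\ge\mu$ contribute at most
$$C\sum_{j\ge\mu}e^{-c(\sqrt j-\sqrt\mu)}\le C\sqrt\mu.$$
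Therefore
$$\Sigma_n(t)=\sum_{0\le j<\mu}K_j+O(\mu^{4/5}).$$

Every $K_j$ lies in the convex cone $\{|\arg z|\le\beta_n\}$. Those with $j\le\mu/2$ are at distance at least $c\mu^{-1/10}$ from both of its sides. So the sum is at distance at least $c\mu^{9/10}$ from the sides. For large $n_0$ this exceeds the error. Hence $|\arg\Sigma_n|\le\beta_n$, and also $|\Sigma_n|\ge K\mu/2$. Lemma 5.2 now gives (5.3), and (5.2) on $J$.

On $[0,T-3\delta]$, estimates (5.4) and (5.5) show that $\Sigma$ and $\theta$ change in total by $o(1)$ as $n_0\to\infty$. So $a+ib$ changes by $o(a_{n_0})$, and (5.2) holds there too.

**Step 5: divergence.** On $[T-2\delta,T]$ we have $\mu_n=n$. Hence $F_0(e_n)\ge\frac12e^{K\delta n/4}$.

The label changes $\xi(x)$ have derivative $1+O(n_0^{-1/5})$. So in each group of $m$ applications, the successful outcomes have weight at least $p_0/2$. Applying $RF_\infty=F_\infty$ repeatedly gives
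$$F_\infty(e_{n_0})\ge\tfrac12\,(p_0/2)^{n-n_0}e^{K\delta n/4}.$$
By (5.1), the right-hand side tends to infinity with $n$. ∎

### 5.4. Proof of $C^1$ illposedness

Choose $\sigma>0$ so that $e^{h_*}(0)$ has $a>\sigma$ on $[0,T_*]$. Call $h$ *good* if it is smooth, $h(0)=h'(0)=0$, and $e^h(0)$ has $a>\sigma$ on $[0,T_*]$.

**Proposition 5.4.** *Let $h$ be good, $0<T\le T_*$ and $M>0$, and let $\epsilon>0$ be small. Then there is a good $\tilde h$ such that*
$$\operatorname{supp}(\tilde h-h)\subset(0,\epsilon),\qquad |\tilde h'-h'|\le2\epsilon,$$
*and its patch has boundary length greater than $M$ for all $t\in[T-\delta,T]$.*

*Proof.* By Proposition 5.3, there is an interval $I\Subset(0,\epsilon)$ on which $|h'|<\epsilon$ and $F_\infty(e^h)=\infty$. By monotone convergence, $\int_IR^nF_0(e^h)\to\infty$.

Let $\eta=\frac\epsilon{4\pi}\sin2\pi\xi$. Finitely many applications of Lemma 5.1 give $h_1$ with
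$$\|\eta\|_{L^2}\int_IF_0(e^{h_1})\,d\xi>M.$$
The same inequality holds over some finite union of closed intervals in $I\cap\{|h_1'|<\epsilon/2\}$. Apply Proposition 2.3 with the profile $\eta$, and with a cutoff supported in this open set and equal to $1$ on those intervals. By Lemma 2.2, for small $\lambda$ the length exceeds $M$ throughout $[T-\delta,T]$.

The slope on $I$ remains below $\epsilon$ at every step, and we can keep $a>\sigma$ at $0$.

Length is a supremum of lengths of inscribed polygons. So by (P3), it is lower semicontinuous in $(h,t)$ for the uniform topology on $h$. The length bound on the compact interval $[T-\delta,T]$ is therefore an open condition on $h$.

Finally, mollify the total perturbation. This preserves the length bound. By (P1) with exponent $\alpha/2$, it also preserves $a>\sigma$ at $0$. ∎

*Proof of Theorem 1.2.* Let $T$ range over $T_*$ and the rationals in $(0,T_*)$. By (3.1), the corresponding intervals $[T-\delta,T]$ cover $(0,T_*]$. List them as $J_1,J_2,\dots$, each occurring infinitely often.

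Starting from $h_0=h_*$, apply Proposition 5.4 successively with $M=n$ and $\epsilon=\epsilon_n$. This gives good functions $h_n$ whose patches have boundary length greater than $n$ throughout $J_n$. Each of these conditions is open in the uniform topology. So we can choose summable $\epsilon_n$, decreasing so fast that all the conditions also hold for $h_\infty=\lim h_n$.

The limit exists in $C^1$, and it is as close to $h_*$ as we wish. It is smooth away from $0$, because the supports of the perturbations shrink to $0$. Every $t\in(0,T_*]$ belongs to infinitely many $J_n$, so the length at time $t$ is infinite. ∎

*Proof of Theorem 1.3.* (1) Consider the Kirchhoff ellipse with semiaxes $A>B$. Its boundary particles move as
$$e^{i\nu t}\big(A\cos(s+\nu t)+iB\sin(s+\nu t)\big),\qquad \nu=\frac{AB}{(A+B)^2}.$$
The squared length of the tangent vector is $B^2+(A^2-B^2)\sin^2(s+\nu t)$. So some point is compressed on $[0,T]$ whenever $\nu T<\pi/2$. This holds for $A/B$ large, and Theorem 1.2 applies.

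(2) It suffices to show that every smooth domain other than a disk has a boundary point with $a>0$ at $t=0$.

Inside the patch, $\bar u=\bar z/(2i)+g(z)$ with $g$ holomorphic. On the boundary, $a=-\operatorname{Re}(g'\mathbf t^2)$, where $\mathbf t$ is the unit tangent. If $\varphi$ is a Riemann map from the unit disk onto the domain, then
$$|\varphi'|^2\,a\circ\varphi=\operatorname{Re}\big(\zeta^2\varphi'(\zeta)^2g'(\varphi(\zeta))\big)\qquad\text{for }|\zeta|=1.$$
The right-hand side has mean zero. So if $a\le0$ everywhere, it vanishes identically, and $g$ is constant.

In that case, $2i\bar u=\bar z-\bar c$ on the boundary for some $c$. The function $2i(z-c)\bar u$ is bounded and holomorphic outside the patch, and its boundary values $|z-c|^2$ are real. It is therefore constant, and the domain is a disk. ∎
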